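\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Leb}{\mathrm{Leb}}

\begin{document}

\title[When can we trust a Bayesian credible ball?]{When can we trust a Bayesian credible ball? A bound on the posterior spread for arbitrary priors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{credible set, frequentist coverage, metric entropy, Gaussian process, Dirichlet process mixture, adaptation}

\begin{abstract}
We study the frequentist coverage of credible sets for arbitrary priors in models with i.i.d.\ observations. First we prove a non-asymptotic inequality which bounds the spread of the posterior by, essentially, the geometric mean of its distance to the truth and the local entropy rate of its support. It needs no conjugacy, log-concavity or prior mass condition, only a tail bound on likelihood ratios. It follows that a credible ball can cover the truth only if the posterior attains the entropy rate. The loss of any diverging factor, a logarithm for instance, sends the coverage to zero. Then we apply this principle to the squared exponential Gaussian process with random length scale and to random series priors, in regression, classification and density estimation, and to Dirichlet process mixtures of wrapped normals. In each case the coverage tends to zero at self-similar truths, and it does so along a subsequence at \emph{every} truth of regularity above $d/2$ that is not infinitely differentiable. Finally we show that, for almost every truth drawn from a Mat\'ern-type process, the pointwise credible intervals cover the truth on a vanishing fraction of the domain.
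\end{abstract}

\maketitle

\section{Introduction}

A Bayesian analysis returns an estimate together with a measure of its accuracy, the spread of the posterior. In nonparametric problems the prior usually contains a hyper-parameter, such as a length scale, a bandwidth or a number of terms, which is learned from the data. Standard examples are the Gaussian process with squared exponential kernel, the Dirichlet process mixture of normals \cite{Lo} and the random series prior.

We take the frequentist point of view that the data come from a fixed distribution. The accuracy of the estimate is then well understood. The theory of \cite{GGV} gives contraction rates for any prior from an entropy bound and a prior mass bound. It shows that the priors above adapt to unknown smoothness and attain the minimax rate up to a power of $\log n$, see \cite{vdVvZ,KRV,STG,GvdV}. These logarithms are commonly regarded as harmless.

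There is no comparable theory for the spread. The classical negative results \cite{Cox,Freedman}, and most of the later results on adaptive credible sets such as \cite{SVZ,Sniekers,Ray}, rest on explicit posteriors in Gaussian models. Two papers are closest to ours. Hadji and Szab\'o \cite{HS} study a diagonal surrogate of the squared exponential prior, with data-driven scale, in Gaussian white noise. They prove that credible balls inflated by $o(\sqrt{\log n})$ miss self-similar signals, and their simulations indicate that undercoverage persists for the true kernel in regression and classification. Rousseau and Szab\'o \cite{RS} prove for sieve priors in general models that inflation by a multiple of $\sqrt{\log n}$ suffices under a polished tail condition. They show that it is necessary in Gaussian regression, and conjecture the same for density estimation and classification. We know of no published result on the coverage of credible balls from Dirichlet process mixtures of normals.

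In this paper we show that such failures are instances of one inequality, valid for every prior. Let $\Pi_n$ be the posterior on densities after $n$ observations from $p_0$, and let $\hat p_n$ be its mean. Bayes' rule and exchangeability give
\begin{equation}\label{eq:identity}
E_0\iint\frac{(p-\hat p_n)^2}{\hat p_n}\,d\mu\,d\Pi_n(p)=E_0\Big[\frac1{n+1}\sum_{i=1}^{n+1}\frac{\hat p_{n+1}(X_i)}{p_0(X_i)}\Big]-1 .
\end{equation}
The left side is the posterior spread. The right side measures how much the posterior overfits, and this is limited by the entropy of its support, whatever the prior. From a truncated and discretized form of \eqref{eq:identity} we deduce that a posterior at distance $\eps$ from the truth, living on a set with local entropy rate $\delta\le\eps$, has radius at most about $\sqrt{\eps\delta}$. So whenever $\eps/\delta\to\infty$, posterior draws agree with each other far better than with the truth, and credible balls fail.

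The three priors above pay about $\log n$ in log prior mass for each degree of freedom that they use. Their error therefore exceeds their entropy rate by a factor of order $\sqrt{\log n}$. We turn this into failure of coverage in non-conjugate models, in any dimension, at every truth of finite smoothness above $d/2$, and also for pointwise intervals.

Identities relating posterior variance to overfitting are known in other forms. In Gaussian noise one follows from \cite{HN} and Stein's lemma \cite{Stein}, and related formulas underlie the information criterion of \cite{Watanabe} and the generalization error of Gibbs algorithms \cite{Aminian}. That noise prevents a Gibbs measure from splitting between distant states is familiar from statistical physics \cite{AW}. What we believe to be new is the entropy bound on the spread and its consequences for coverage.

Section \ref{sec:main} introduces the setting and states the results, first for arbitrary priors and then for the three adaptive priors. Section \ref{sec:discussion} discusses their scope. All proofs are in the Appendix.

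\section{Main results}\label{sec:main}

\subsection{Model description}
We observe an i.i.d.\ sample $X_1,\dots,X_n$ from a density $p_0$ with respect to a $\sigma$-finite measure $\mu$, and write $P_0,E_0$ for probability and expectation. The prior $\Pi$ is any probability measure on a set of densities. We assume that $p_0$ and these densities are strictly positive, and that $(p,x)\mapsto p(x)$ and all sets and choices below are measurable. The posterior is $\Pi_n$, its mean is $\hat p_n=\int p\,d\Pi_n(p)$, and $h^2(p,q)=\int(\sqrt p-\sqrt q)^2d\mu$. We write $N(\eta,B)$ for the least number of Hellinger balls of radius $\eta$ with centres in $B$ that cover $B$.

\subsection{Uncertainty quantification}
Fix $\alpha\in(0,1)$. Let $r^*$ be the infimum of the radii of Hellinger balls with posterior mass at least $1-\alpha$. A \emph{Hellinger credible ball} is any ball of posterior mass at least $1-\alpha$ whose radius $r$ is at most $2r^*$. If $\tilde p$ is its centre, its inflation by a factor $L\ge1$ is
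\begin{equation}\label{def:credible}
\hat C_n(L)=\{p:\ h(p,\tilde p)\le Lr\}.
\end{equation}

\subsubsection{Coverage of credible sets - arbitrary priors}
Our basic result is the following bound.

\begin{theorem}\label{thm:spread}
Let $\Pi$ be any prior concentrated on a set $B\subset\{p:h(p,p_0)\le\eps\}$. For $\eta\ge0$ and $\lambda\ge1$ put $N=N(\eta,B)$ and $\tau=\sup_{p\in B}\int(p-\lambda p_0)_+d\mu$. Then for every $n\ge 1$
\begin{equation}\label{eq:spread}
E_0\int h^2(p,\hat p_n)\,d\Pi_n(p)\le10\eta^2+12\tau+6\eps\sqrt{\frac{\lambda\log N}{n}}+\frac{\lambda\log N}{n}.
\end{equation}
\end{theorem}
\begin{proof} See Section \ref{sec:proof:spread}.\end{proof}

The term linear in $\eps$ has the right order. Let $p_0$ be standard normal and $\Pi$ uniform on the two normal densities with means $\pm\eps$ and variance one, where $n^{-1/2}\le\eps\le1$. The log posterior odds $2\eps\sum X_i$ lie in $[-1,1]$ with probability of order $1/(\eps\sqrt n)$, so the left side of \eqref{eq:spread} is at least a multiple of $\eps/\sqrt n$.

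The term $\tau$, which vanishes for bounded likelihood ratios, cannot be dropped. Let $\Pi$ be uniform on $(1-\eps^2)p_0+\eps^2q_\pm$, where $q_+$ and $q_-$ live on disjoint sets of $P_0$-probability $o(1/n)$. With high probability the posterior equals the prior, and its squared spread is of order $\eps^2$.

To pass to coverage we describe a set $S$ of densities by its local entropy at $p_0$.

\begin{assumption}\label{ass:entropy}
The set $S$ and the numbers $\delta>0$, $\lambda\ge1$ satisfy $\int(p-\lambda p_0)_+d\mu\le\delta^2$ for all $p\in S$, and
$$\log N\big(\delta,\{p\in S:h(p,p_0)\le M\delta\}\big)\le n\delta^2\log M\qquad\text{for all }M\ge2.$$
\end{assumption}

We call $\delta$ the entropy rate of $S$. For a regular $D$-dimensional model it is of order $\sqrt{D/n}$. The next theorem bounds the coverage by the posterior mass within a multiple of $\delta$ of the truth.

\begin{theorem}\label{thm:coverage}
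There is a universal constant $C$ such that, for every prior $\Pi$, every $(S,\delta,\lambda)$ satisfying Assumption \ref{ass:entropy}, and all $n,L\ge1$ and $M\ge2$,
$$\alpha(1-\alpha)\,P_0\big(p_0\in\hat C_n(L)\big)\le E_0\Pi_n\big(h(p,p_0)<M\delta\big)+2E_0\Pi_n(S^c)+C\lambda L^2\frac{\sqrt{\log M}}{M}.$$
\end{theorem}
\begin{proof} See Section \ref{sec:proof:coverage}.\end{proof}

For instance, let $S$ be the set of densities in a $\beta$-H\"older ball on $[0,1]^d$ that are bounded below by a positive constant, and let $p_0\in S$. Since $\log N(\delta,S)\lesssim\delta^{-d/\beta}$, Assumption \ref{ass:entropy} holds with $\lambda$ fixed and $\delta$ a multiple of the minimax rate $n^{-\beta/(2\beta+d)}$. Theorem \ref{thm:coverage} then gives the following.

\begin{corollary}
Let $S$ be this H\"older class and take any sequence of priors with $E_0\Pi_n(S^c)\to0$. If $E_0\Pi_n(h(p,p_0)<M_nn^{-\beta/(2\beta+d)})\to0$ for some $M_n\to\infty$, however slowly, then $P_0(p_0\in\hat C_n(L))\to0$ for every $L$.
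\end{corollary}

\subsubsection{Coverage of credible sets - adaptive priors}
We now index the densities by a continuous function $f$ on $[0,1]^d$, with true value $f_0$, and write $\|\cdot\|$ for the $L_2$-norm. We consider four models. In the first two we observe pairs $(x,y)$, where $x$ has a density bounded away from zero and infinity.
\begin{itemize}
\item \emph{Regression:} $y\,|\,x\sim N(f(x),1)$.
\item \emph{Classification:} $P(y=1\,|\,x)=1/(1+e^{-f(x)})$.
\item \emph{Log-density estimation:} $p_f=e^f/\int e^f$. Here $\int f_0=0$, and a draw $f$ from the prior is replaced by $f-\int f$.
\item \emph{Density estimation:} $p_f=f$, with $f_0$ bounded away from zero.
\end{itemize}
Each prior has a hyper-parameter $A>0$. The priors (GP) and (RS) are used in the first three models, and (DP) in the fourth.
\begin{itemize}
\item[(GP)] Given $A=a$, $f$ is the centred Gaussian process with covariance $e^{-a^2|x-x'|^2}$.
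\item[(RS)] Given the integer $A=a$, $f=\sum_{|k|_\infty\le a}\theta_ke_k$. Here $(e_k)_{k\in\ZZ^d}$ is the real orthonormal trigonometric basis, and the $\theta_k$ are i.i.d.\ with a bounded, continuous, positive density with exponential tails.
\item[(DP)] Given $A=a$, $f=\phi_a*G$ on the torus $\RR^d/\ZZ^d$. Here $\phi_a$ is the wrapped $N(0,a^{-2}I)$ density, and $G$ is a Dirichlet process whose base measure $\nu$ has a density bounded away from zero and infinity.
\end{itemize}

\begin{assumption}\label{ass:hyper}
The density or mass function $\pi_A$ of $A$ satisfies $e^{-Ca^d\log a}\le\pi_A(a)\le e^{-ca^d}$ for some $c,C>0$ and all large $a$.
\end{assumption}

This includes the gamma prior on $A^d$ of \cite{vdVvZ}. The truth is taken from the Besov space $\Theta^\beta=B^\beta_{2,\infty}$, which contains the H\"older and Sobolev classes of order $\beta$. That is,
\begin{equation}\label{def:besov}
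f_0(x)=\int c(\omega)e^{i\omega\cdot x}\,d\omega,\qquad c\in L_2,\qquad\sup_{R\ge1}R^{2\beta}\int_{|\omega|>R}|c(\omega)|^2d\omega<\infty,
\end{equation}
where $d\omega$ is Lebesgue measure on $\RR^d$ for (GP), and counting measure on $2\pi\ZZ^d$ for the periodic priors (RS) and (DP).

Let $\chi\equiv1$ for the periodic priors. For (GP) let $\chi$ be a smooth function with values in $[0,1]$ and compact support in $(0,1)^d$. Denote by $b(R)$ the $L_2$-norm of the part of the Fourier series of $\chi f_0$ with frequencies $|\omega|>R$. We call $f_0\in\Theta^\beta$ \emph{self-similar} if $\liminf_{R\to\infty}R^\beta b(R)>0$ for some $\chi$. This asks only for a lower bound on tail sums, not on each coefficient as in \cite{HS}.

Besides \eqref{def:credible} we consider the usual ball $\{f:\|f-\hat f_n\|\le Lr_\alpha\}$, where $\hat f_n$ is the posterior mean and $r_\alpha$ the posterior $(1-\alpha)$-quantile of $\|f-\hat f_n\|$. In the next theorem $\hat C_n(L)$ stands for either ball.

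\begin{theorem}\label{thm:adaptive}
Consider any of the above pairs of model and prior under Assumption \ref{ass:hyper}. Let $f_0\in\Theta^\beta$ for some $\beta>d/2$, and let $1\le L_n=o\big((\log n/\log\log n)^{1/4}\big)$.
\begin{itemize}
\item[(i)] If $f_0$ is self-similar, then $P_0(f_0\in\hat C_n(L_n))\to0$.
\item[(ii)] If $f_0$ is not infinitely differentiable, on $(0,1)^d$ for (GP) or on the torus for (RS) and (DP), then $\liminf_nP_0(f_0\in\hat C_n(L_n))=0$.
\end{itemize}
\end{theorem}
\begin{proof} See Section \ref{sec:proof:adaptive}.\end{proof}

Adaptive confidence sets must fail at some truths, and the known counterexamples are built from special sequences with gaps \cite{SVZ}. Part (ii) is of a different kind, since no truth of finite smoothness is exempt. If the coverage at $f_0\in\Theta^\beta$ stays bounded away from zero, at any level and with any constant inflation, then $f_0$ is $C^\infty$.

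In practice one mostly reports pointwise intervals. Let $s_n(x)$ be the posterior standard deviation of $f(x)$. By Chebyshev's inequality the equal-tailed credible interval lies within $\hat f_n(x)\pm\sqrt{2/\alpha}\,s_n(x)$. For smoothing splines it has been argued that such intervals cover at a fraction of points close to the nominal level \cite{Nychka}. For the present priors this fraction tends to zero at typical truths. We draw the truth from the periodic Mat\'ern-type process
$$Z=\sum_{k\in\ZZ^d}(1+|k|)^{-\beta-d/2}\xi_ke_k,\qquad\xi_k\stackrel{iid}{\sim}N(0,1),\quad\beta>d/2.$$

\begin{theorem}\label{thm:pointwise}
Take the model, the prior and $L_n$ as in Theorem \ref{thm:adaptive}. For almost every realization of $Z$, and every $f_0=c_1+c_2Z$ with $c_2\ne0$ that is a possible truth in the model,
$$\int_{[0,1]^d}P_0\big(|f_0(x)-\hat f_n(x)|\le L_ns_n(x)\big)\,dx\to0.$$
\end{theorem}
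\begin{proof} See Section \ref{sec:proof:pointwise}.\end{proof}

\section{Discussion}\label{sec:discussion}
Contraction rates depend on entropy and on prior mass. Theorem \ref{thm:coverage} shows that when prior mass makes the rate slower than entropy requires, the credible ball does not register the whole loss. A rate that is optimal ``up to logarithmic factors'' is therefore no support for the accompanying uncertainty statement. To obtain coverage one has to remove the logarithm, as the block priors of \cite{GZ} do, or else change the radius or the centre of the ball, as in \cite{HS,RS}. The condition in Theorem \ref{thm:coverage} is necessary for coverage, and we do not claim that it is sufficient.

Several questions remain open. Theorem \ref{thm:adaptive} excludes inflation up to about $(\log n)^{1/4}$, whereas explicit computations reach $(\log n)^{1/2}$ in the conjugate settings of \cite{HS,RS}. For trigonometric series priors we thus confirm the failure conjectured in \cite{RS}, but not its exact order. Our argument uses Bayes' rule for a fixed prior, so it covers hierarchical but not empirical Bayes procedures. In the applications we need $\beta>d/2$ and, for mixtures, a compact sample space, in order to control likelihood ratios. Theorems \ref{thm:spread} and \ref{thm:coverage} also hold on $\RR^d$, but we have not verified their conditions for normal mixtures there.

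\appendix

\section{Proofs for arbitrary priors}

\subsection{Proof of Theorem \ref{thm:spread}}\label{sec:proof:spread}
Let $q_1,\dots,q_N\in B$ be the centres of a cover and put $\tilde q_j=q_j\wedge\lambda p_0$. For $p\in B$ let $q_p=\tilde q_j$, where $j$ is the first index with $h(p,q_j)\le\eta$. We have $h^2(q_j,\tilde q_j)\le\int(q_j-\tilde q_j)d\mu\le\tau$, and the truncation moves $q_j$ towards $p_0$. Hence
\begin{equation}\label{eq:qp}
1-\tau\le\int q_p\,d\mu\le1,\qquad h^2(p,q_p)\le2\eta^2+2\tau,\qquad h(\tilde q_j,p_0)\le\eps.
\end{equation}

Write $\langle\cdot\rangle_m$ for integration over $p$ with respect to $\Pi_m$, and $\mathbb P_m$ for the empirical measure. Introduce a further observation $X_{n+1}$. By Bayes' rule,
$$\langle q_p(X_{n+1})\rangle_{n+1}=\frac{\langle q_p(X_{n+1})p(X_{n+1})\rangle_n}{\hat p_n(X_{n+1})}.$$
Divide by $p_0(X_{n+1})$ and take expectations. Since $\Pi_{n+1}$ is symmetric in the observations and $P_0(\tilde q_j/p_0)\le1$, we get
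\begin{equation}\label{eq:loo}
E_0\int\frac{\langle q_pp\rangle_n}{\hat p_n}d\mu=E_0\Big\langle\mathbb P_{n+1}\frac{q_p}{p_0}\Big\rangle_{n+1}\le1+W,\qquad W=E_0\max_{j\le N}(\mathbb P_{n+1}-P_0)\frac{\tilde q_j}{p_0}.
\end{equation}
(The same computation with $p$ in place of $q_p$ gives \eqref{eq:identity}.) By Lemma \ref{lem:elementary}, pointwise on the sample space,
\begin{align*}
\frac{\langle q_pp\rangle_n}{\hat p_n}&=\langle q_p\rangle_n+\frac{\langle(p-\hat p_n)(q_p-\hat p_n)\rangle_n}{\hat p_n}\\
&\ge\langle q_p\rangle_n+\tfrac12\big\langle(\sqrt p-\sqrt{\hat p_n})^2\big\rangle_n-\tfrac52\big\langle(\sqrt p-\sqrt{q_p})^2\big\rangle_n.
\end{align*}
Integrating and using \eqref{eq:qp} and \eqref{eq:loo} gives
$$E_0\langle h^2(p,\hat p_n)\rangle_n\le10\eta^2+12\tau+2W.$$
The functions $\tilde q_j/p_0$ take values in $[0,\lambda]$, and their variances are at most
$$\int\frac{(\tilde q_j-p_0)^2}{p_0}d\mu\le(1+\sqrt\lambda)^2h^2(\tilde q_j,p_0)\le4\lambda\eps^2.$$
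The maximal form of Bernstein's inequality \cite[Corollary 2.6]{BLM} therefore gives $W\le\sqrt{8\lambda\eps^2(\log N)/n}+\lambda(\log N)/(3n)$. This proves \eqref{eq:spread}.\qed

\subsection{Proof of Theorem \ref{thm:coverage}}\label{sec:proof:coverage}
Let $S_M=\{p\in S:h(p,p_0)\le M\delta\}$. If $\Pi(S_M)>0$, the posterior conditioned on $S_M$ is the posterior of the prior conditioned on $S_M$. Apply Theorem \ref{thm:spread} to this prior with $\eps=M\delta$ and $\eta=\delta$. The right side of \eqref{eq:spread} is at most
$$\delta^2\big(22+6M\sqrt{\lambda\log M}+\lambda\log M\big)\le20\lambda\delta^2M\sqrt{\log M}.$$
By the triangle inequality, for all $M\ge2$,
\begin{equation}\label{eq:replica}
E_0\int_{S_M}\int_{S_M}h^2(p,p')\,d\Pi_n(p)\,d\Pi_n(p')\le80\lambda\delta^2M\sqrt{\log M}.
\end{equation}

Let $\mathbf P$ be the joint law of the data and two conditionally independent posterior draws $p,p'$. Put $t=1/(8L)$ and $H=\{h(p,p')\ge t\,h(p,p_0)\}$.

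Suppose that $H$ occurs, that $p,p'\in S$ and that $h(p,p_0)\ge M\delta$. Let $u=h(p,p_0)\vee h(p',p_0)$. Then $h(p,p')\ge tu/2$. This is clear if $h(p,p_0)\ge u/2$, and otherwise $h(p,p')\ge u/2$ by the triangle inequality. Choose $j\ge1$ such that $M_j=2^jM$ satisfies $M_j\delta/2\le u<M_j\delta$. Then $p,p'\in S_{M_j}$ and $h(p,p')\ge tM_j\delta/4$. By Markov's inequality and \eqref{eq:replica},
$$\mathbf P(H)\le E_0\Pi_n\big(h(p,p_0)<M\delta\big)+2E_0\Pi_n(S^c)+\sum_{j\ge1}\frac{1280\,\lambda\sqrt{\log M_j}}{t^2M_j}.$$
The sum is at most a universal constant times $\lambda L^2\sqrt{\log M}/M$.

It remains to show that $\mathbf P(H)\ge\alpha(1-\alpha)P_0(p_0\in\hat C_n(L))$. Fix data for which $p_0\in\hat C_n(L)$. Every $p\in\hat C_n(1)$ satisfies $h(p,p_0)\le(L+1)r\le4Lr^*$, that is, $t\,h(p,p_0)\le r^*/2$. If $r^*>0$, the ball of radius $r^*/2$ around $p$ has posterior mass less than $1-\alpha$, so $H$ has probability at least $\alpha$ given such a $p$. If $r^*=0$, it has probability one. Since $\Pi_n(\hat C_n(1))\ge1-\alpha$, the claim follows.\qed

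\section{Some properties of the adaptive posteriors}

From here on $f_0\in\Theta^\beta$ with $\beta>d/2$, and constants may depend on $f_0$, the model and the prior. Let $f_0^R$ be the integral \eqref{def:besov} restricted to $|\omega|\le R$. The Cauchy--Schwarz inequality on dyadic shells gives
\begin{equation}\label{eq:truncation}
\|f_0-f_0^R\|\lesssim R^{-\beta},\qquad\|f_0-f_0^R\|_\infty\le\int_{|\omega|>R}|c(\omega)|\,d\omega\lesssim R^{d/2-\beta}.
\end{equation}

\subsection{The models}
Let $c_f=\log\int e^f-\log\int e^{f_0}$ in the log-density model and $c_f=0$ otherwise. For a small enough $\rho>0$ and $U=\{f:\|f-f_0\|_\infty\le\rho\}$ the following hold.
\begin{itemize}
\item[(M1)] For $f,g\in U$ we have $h(p_f,p_g)\asymp\|f-g\|$, and both $P_0\log(p_0/p_f)$ and $P_0\log^2(p_0/p_f)$ are $\lesssim\|f-f_0\|^2$.
\item[(M2)] For all $f$ we have $\int\min\{(f-f_0-c_f)^2,1\}\lesssim h^2(p_f,p_0)$.
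\item[(M3)] If $\|f-g\|_\infty\le1$, then $h^2(p_f,p_g)\lesssim\|f-g\|_\infty$.
\item[(M4)] For $f\in U$ we have $\int(p_f-2p_0)_+d\mu\le\exp(-c/\|f-f_0\|_\infty^2)$.
\end{itemize}
In regression, $h^2(p_f,p_g)$ is the design average of $2(1-e^{-(f-g)^2/8})$. Given $x$, the log-likelihood ratio $\log(p_f/p_0)$ is $N(-\Delta^2/2,\Delta^2)$ under $P_0$ and $N(\Delta^2/2,\Delta^2)$ under $P_f$, where $\Delta=f(x)-f_0(x)$. This gives all four statements, with (M4) following from the bound $P_f(p_f>2p_0)$.

In the other models $p_f/p_0\in[1/2,2]$ on $U$. This gives (M4) and bounds the two moments in (M1) by a multiple of $h^2(p_f,p_0)$. The rest follows pointwise, because $\sqrt{p_f}$ is a strictly monotone function of $f-c_f$ with derivative bounded away from zero and infinity near $f_0$. In the log-density model we also use $\|f-g-c_f+c_g\|^2=\|f-g\|^2+(c_f-c_g)^2$ and $|c_f-c_g|\lesssim\|f-g\|$ on $U$.

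\subsection{The priors}
Let $\Omega=\pi\ZZ^d$ for (GP) and $\Omega=2\pi\ZZ^d$ otherwise. Let $V_R$ be the space of real functions $v=\sum_{\omega\in\Omega,|\omega|\le R}c_\omega e^{i\omega\cdot x}$, so that $\dim V_R\lesssim R^d$. Define
\begin{align*}
F_n(R)&=\Big\{f:\ \|f-v\|_\infty\le1/n\text{ for some }v\in V_R\text{ with }\sum|c_\omega|\le n^2\Big\},\\
\psi(\eps)&=-\log\Pi\big(f\in U:\|f-f_0\|\le\eps\big).
\end{align*}
The next proposition contains all that we use about the priors. Inequality \eqref{eq:price} says that, near the truth, each dimension costs a multiple of $\log n$.

\begin{proposition}\label{prop:priors}
Each of the three priors satisfies $\int\|f\|^4d\Pi(f)<\infty$ and
\begin{equation}\label{eq:mass}
\psi(\eps)\lesssim\eps^{-d/\beta}\log(1/\eps)\qquad\text{as }\eps\to0.
\end{equation}
For every $c>0$ there is a $K$ such that, for large $n$ and all $T\in[n^c,n^{1/2}]$,
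\begin{align}
\Pi\big(f\notin F_n(T^{1/d}\log n)\big)&\le e^{-T},\label{eq:crude}\\
\Pi\big(f\notin F_n((KT/\log n)^{1/d}),\ \|f-f_0\|\le n^{-1/4}\big)&\le e^{-T}.\label{eq:price}
\end{align}
\end{proposition}
\begin{proof} See Section \ref{sec:proof:priors}.\end{proof}

\subsection{The posterior}
Let $n$ run through a subsequence of the integers. We call $(\eps_n)$ \emph{admissible} if $T_n=n\eps_n^2$ satisfies
$$\psi(\eps_n)\le T_n,\qquad n^c\le T_n\le n^{d/(2s+d)}\qquad\text{for some }c>0,\ s\in(d/2,\beta).$$
By (M1) and \cite[Lemma 8.1]{GGV}, we then have $\int\prod_i(p_f/p_0)(X_i)\,d\Pi(f)\ge e^{-C_1T_n}$ with probability tending to one. The constant $C_1$ depends only on $f_0$ and the model. By Fubini's theorem and Markov's inequality, for deterministic $g_n\ge0$,
\begin{equation}\label{eq:transfer}
\int g_n\,d\Pi_n=O_P\Big(e^{C_1T_n}\int g_n\,d\Pi\Big).
\end{equation}

\begin{proposition}\label{prop:posterior}
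Let $(\eps_n)$ be admissible. There are $K,\kappa>0$ such that, with $R_n=(KT_n/\log n)^{1/d}$ and
$$B_n=\{f\in F_n(R_n):\ \|f-f_0\|\le K\eps_n,\ \|f-f_0\|_\infty\le n^{-\kappa}\},$$
the following hold along the subsequence.
\begin{itemize}
\item[(a)] $\int_{B_n^c}(1+\|f-f_0\|^2)\,d\Pi_n=O_P(e^{-T_n})$.
\item[(b)] For large $n$, the set $\{p_f:f\in B_n\}$ satisfies Assumption \ref{ass:entropy} with $\lambda=2$ and $\delta=\delta_n\asymp\eps_n/\sqrt{\log n}$.
\item[(c)] $\int\|f-\hat f_n\|^2d\Pi_n=O_P\big(\eps_n^2\sqrt{\log\log n/\log n}\big)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Call a sequence of sets negligible if its posterior mass is $O_P(e^{-(C_1+2)T_n})$. By \eqref{eq:transfer}, sets of prior mass at most $e^{-T}$, with $T=(2C_1+2)T_n$, are negligible.

We also use the tests of Le Cam and Birg\'e \cite[Appendix D]{GvdV}. If $h(p_1,p_0)\ge r$, there is a test of $p_0$ against $\{p:h(p,p_1)\le r/2\}$ with both errors at most $e^{-c_0nr^2}$, for a universal $c_0>0$. By (M3), $F_n(R)$ is covered by $\exp(CR^d\log n)$ sets of Hellinger diameter $O(n^{-1/2})=o(\eps_n)$. Take the maximum of the corresponding tests and argue as for \eqref{eq:transfer}. This shows, for a large constant $C_2$, that
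\begin{equation}\label{eq:tests}
\{f\in F_n(R):h(p_f,p_0)>r\}\text{ is negligible if }nr^2\ge C_2(R^d\log n+T_n).
\end{equation}

Take $s'\in(d/2,s)$ and $R_*=n^{1/(2s'+d)}$. Apply \eqref{eq:crude}, and then \eqref{eq:tests} with $R=T^{1/d}\log n$ and $r=R_*^{-s'}$. This is allowed because $nr^2=R_*^d$ exceeds $T_n$ by a power of $n$. So outside a negligible set, $f\in F_n(R_*)$ and $h(p_f,p_0)\le R_*^{-s'}$. For such $f$, Lemma \ref{lem:sup} gives $\|f-f_0\|_\infty\le n^{-\kappa}$. Then (M1) gives $\|f-f_0\|\le n^{-1/4}$, as $s'/(2s'+d)>1/4$.

Now \eqref{eq:price} shows that outside a negligible set $f\in F_n(R)$ with $R^d\asymp T_n/\log n$. A second application of \eqref{eq:tests}, with $r$ a large multiple of $\eps_n$, together with (M1), shows that $B_n^c$ is negligible for large $K$. Finally, $\int\|f-f_0\|^4d\Pi_n=O_P(e^{C_1T_n})$ by \eqref{eq:transfer}, and (a) follows from the Cauchy--Schwarz inequality.

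(b) Let $D=\dim V_{R_n}\lesssim T_n/\log n$ and $\delta=K'\eps_n/\sqrt{\log n}$. Consider a subset of $\{f\in B_n:h(p_f,p_0)\le M\delta\}$ that is $\delta$-separated in Hellinger distance. By (M1) and $1/n=o(\delta)$, the approximants of its elements in $V_{R_n}$ are $c\delta$-separated in $L_2$ and lie in a ball of radius $CM\delta$. By a volume comparison there are at most $(C'M)^D\le M^{C''D}$ of them, for $M\ge2$. A maximal separated set is a cover, and $C''D\le n\delta^2$ for large $K'$. The tail condition follows from (M4).

(c) The left side equals $\frac12\iint\|f-f'\|^2d\Pi_n\,d\Pi_n$. By (a), the part outside $B_n\times B_n$ is $O_P(e^{-T_n})$. On $B_n\times B_n$ use (M1) and \eqref{eq:replica} with $M$ a large multiple of $\sqrt{\log n}$.
\end{proof}

\section{Proof of Theorem \ref{thm:adaptive}}\label{sec:proof:adaptive}
We first show that it is enough to find an admissible sequence and $\gamma>0$ with
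\begin{equation}\label{eq:far}
E_0\Pi_n\big(f\in B_n:\|f-f_0\|\le\gamma\eps_n\big)\to0.
\end{equation}
For the Hellinger ball, apply Theorem \ref{thm:coverage} with the set in Proposition \ref{prop:posterior}(b) and $M$ a small multiple of $\sqrt{\log n}$. The first term of the bound tends to zero by \eqref{eq:far} and (M1), the second by Proposition \ref{prop:posterior}(a), and the third by the condition on $L_n$.

For the $L_2$-ball, Proposition \ref{prop:posterior}(c) and Markov's inequality give $L_nr_\alpha=o_P(\eps_n)$. They also show that the posterior mass of $\{\|f-\hat f_n\|\le\gamma\eps_n/2\}$ tends to one. So does the mass of $\{\|f-f_0\|>\gamma\eps_n\}$. Hence $\|\hat f_n-f_0\|\ge\gamma\eps_n/2>L_nr_\alpha$ with probability tending to one.

\subsection{Proof of (i)}
By \eqref{eq:mass}, for a large constant $C$ the full sequence
\begin{equation}\label{eq:rate}
\eps_n=C(n/\log n)^{-\beta/(2\beta+d)}
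\end{equation}
is admissible, and $R_n\asymp(n/\log n)^{1/(2\beta+d)}$. By Lemma \ref{lem:lower} and self-similarity, every $f\in B_n$ satisfies $\|f-f_0\|\ge b(2R_n)-2/n\gtrsim\eps_n$. So the set in \eqref{eq:far} is empty for small $\gamma$.

\subsection{Proof of (ii)}
We claim that for some $c>0$ there are arbitrarily small $\eps$ with $\psi(\eps)\ge\eps^{-2c}$. Suppose not, and fix $c\in(0,1/2)$. Then $\psi(n^{-1/4})<n^c$ for large $n$. By \eqref{eq:price} with $T=n^c$, some $f\in F_n(n^{c/d})$ satisfies $\|f-f_0\|\le n^{-1/4}$. Lemma \ref{lem:lower} gives $b(2n^{c/d})\le2n^{-1/4}$. As $c$ is arbitrary, $b$ decreases faster than any power, for every $\chi$. Then $f_0$ is infinitely differentiable, a contradiction.

With $c$ as in the claim, put $Q=2(C_1+1)$, $\gamma=Q^{-1/c}$ and $u_j=Q^{-j}\psi(\gamma^j)$. If $\psi(\eps)\ge\eps^{-2c}$ for some $\eps\in(\gamma^j,\gamma^{j-1}]$, then $u_j\ge Q^{j-2}$ by the monotonicity of $\psi$. So $(u_j)$ is unbounded, and $u_{j+1}\ge u_j\vee1$ for infinitely many $j$. For such $j$ put
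$$\eps=\gamma^j,\qquad T'=\psi(\gamma\eps)/Q=u_{j+1}Q^j,\qquad n=\lceil T'/\eps^2\rceil,\qquad\eps_n=\eps.$$
Then $T'\ge\psi(\eps)\vee\eps^{-c}$ and $T'\le T_n\le2T'$. Fix $s\in(d/2,\beta)$. By \eqref{eq:mass}, $\eps^{-c}\le T_n\le\eps^{-d/s}$ for large $j$. Since $n=T_n/\eps^2$, this means $n^{c/(2+c)}\le T_n\le n^{d/(2s+d)}$. We have thus obtained an admissible subsequence. Along it $\psi(\gamma\eps_n)=QT'\ge(C_1+1)T_n$, so \eqref{eq:far} follows from \eqref{eq:transfer}. (This last step is the lower bound argument of \cite{Castillo}.)\qed

\section{Proof of Theorem \ref{thm:pointwise}}\label{sec:proof:pointwise}
By the strong law of large numbers, $\sum_{|k|\le R}\xi_k^2=O(R^d)$ almost surely. Hence $Z$ lies in the periodic space $\Theta^\beta$. Multiplication by a smooth cut-off shows that it also lies in the space used for (GP). Fix a realization of $Z$ with this property for which the conclusion of Lemma \ref{lem:anti} holds.

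Take $\eps_n$ as in \eqref{eq:rate} and put $\varrho_n=(n/\log n)^{1/(2\beta+d)}$. Then $\eps_n\asymp\varrho_n^{-\beta}$, and $R_n\le Q\varrho_n$ for some integer $Q$. Let $v_n$ be the $L_2$-projection of $\hat f_n$ on $V_{Q\varrho_n}$. The distance to a subspace is convex, so Proposition \ref{prop:posterior}(a) gives
$$\|\hat f_n-v_n\|\le\frac1n+\int_{B_n^c}\|f\|\,d\Pi_n=o_P(\eps_n).$$
By Proposition \ref{prop:posterior}(c), also $L_n\|s_n\|=o_P(\eps_n)$.

Fix $w\in(0,1)$ and take $t$ from Lemma \ref{lem:anti}. By Chebyshev's inequality, the set where $|\hat f_n-v_n|+L_ns_n>|c_2|t\varrho_n^{-\beta}$ has Lebesgue measure $o_P(1)$. At any other point $x$, coverage implies
$$\big|Z(x)-(v_n(x)-c_1)/c_2\big|\le t\varrho_n^{-\beta}.$$
As $(v_n-c_1)/c_2\in V_{Q\varrho_n}$, the covered points have measure at most $w+o_P(1)$. Since $w$ is arbitrary, the theorem follows by bounded convergence and Fubini's theorem.\qed

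\section{Proof of Proposition \ref{prop:priors}}\label{sec:proof:priors}
Write $\Pi_a$ for the prior given $A=a$. The fourth moment of $\|f\|$ under $\Pi_a$ is $\lesssim(1+a)^{2d}$ for all three priors, and hence it is finite under $\Pi$. Let $\ell_n=\sqrt{\log n}$ for (GP) and (DP), and $\ell_n=1$ for (RS). We verify three claims for each prior.
\begin{itemize}
\item[(1)] For large $R$ there is an $a_R\in[\sqrt R,R]$ such that $\Pi_a(\|f-f_0^R\|_\infty\le R^{-\beta})\ge e^{-CR^d\log R}$ for $a\in[a_R,a_R+1]$.
\end{itemize}
For every $c>0$ there are $K_1,c_1>0$ such that, for large $n$ and $n^c\le R^d\le n^{2/3}$:
\begin{itemize}
\item[(2)] if $a\ell_n\le R/K_1$, then $\Pi_a(f\notin F_n(R))\le e^{-n}$;
\item[(3)] if $a\ell_n>R/K_1$, then $\Pi_a(\|f-f_0\|\le n^{-1/4})\le e^{-c_1R^d\log n}$.
\end{itemize}
Claim (1), Assumption \ref{ass:hyper} and \eqref{eq:truncation} give \eqref{eq:mass}. Claim (2) and Assumption \ref{ass:hyper} give \eqref{eq:crude}. Claims (2) and (3), used with $c/2$ in place of $c$, give \eqref{eq:price} with $K=1/c_1$.

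The centring in the log-density model does no harm. We prove (1) before centring, which affects only the constants in \eqref{eq:mass}. We prove (2) with $1/(2n)$ and $n^2/3$ in place of $1/n$ and $n^2$. For (GP) and (RS), the proof of (3) uses only projections orthogonal to the constants.

We shall use repeatedly that, for $a>0$, $r\ge1$ and fixed $c>0$,
\begin{equation}\label{eq:gausstail}
\sum_{\omega\in\Omega,\,|\omega|>r}e^{-c|\omega|^2/a^2}\lesssim(1+a)^de^{-cr^2/(2a^2)}.
\end{equation}

\subsection{The Gaussian process}
Let $W$ be the process on $\RR^d$. Its spectral measure is $\mu_a=N(0,2a^2I)$, with density $(4\pi a^2)^{-d/2}e^{-|\omega|^2/(4a^2)}$. Take a smooth $\zeta$ that equals one on $[0,1]^d$ and has support in $(-1/2,3/2)^d$. Expand $\zeta W=\sum_{\omega\in\Omega}c_\omega e^{i\omega\cdot x}$ on the larger cube. Then
$$E|c_\omega|^2=4^{-d}\int|\hat\zeta(\omega-u)|^2d\mu_a(u),$$
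which is bounded. Split the integral at $|u|=|\omega|/2$ and use the rapid decay of $\hat\zeta$ and \eqref{eq:gausstail}. For every $m$ this gives
\begin{equation}\label{eq:coeftail}
\sum_{|\omega|>r}(E|c_\omega|^2)^{1/2}\le C_mr^{-m}+C(1+a)^de^{-c'r^2/a^2}.
\end{equation}

\emph{Claim (1).} Let $a_R=K_2R/\sqrt{\log R}$ with $4K_2^2\beta\ge1$, so that $e^{R^2/(4a^2)}\le R^\beta\le a^{2\beta}$. By \cite[Lemma 4.1]{vdVvZ}, the squared norm of $f_0^R$ in the reproducing kernel Hilbert space is at most a multiple of
$$a^d\int_{|\omega|\le R}|c(\omega)|^2e^{|\omega|^2/(4a^2)}d\omega\lesssim a^d\big(1+a^{-2\beta}R^\beta\big)\lesssim R^d,$$
where we split the integral at $|\omega|=a$. The Cameron--Martin formula and symmetry reduce the claim to $P(\|W\|_\infty\le R^{-\beta})\ge e^{-CR^d\log R}$.

For $r=K_3R$ with $K_3$ large, \eqref{eq:coeftail} is at most $R^{-\beta}/4$. So $\sum_{|\omega|>r}|c_\omega|\le R^{-\beta}/2$ with probability at least $1/2$. Each of the $O(R^d)$ real and imaginary parts of the $c_\omega$ with $|\omega|\le r$ is at most $R^{-\beta-d-1}$ in absolute value with probability $\gtrsim R^{-\beta-d-1}$. These events are symmetric and convex. By the Gaussian correlation inequality \cite{Royen}, the probability of their intersection is at least the product of their probabilities. On the intersection $\|W\|_\infty\le R^{-\beta}$.

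\emph{Claim (2).} For large $K_1$ and $m$, the bound \eqref{eq:coeftail} with $r=R$ is at most $n^{-2}$. Also $\sum_{|\omega|\le R}(E|c_\omega|^2)^{1/2}\lesssim n^{2/3}$. A seminorm $Y$ of a centred Gaussian vector satisfies $P(Y>t(EY^2)^{1/2})\le4e^{-t^2/8}$ \cite[Section 3.1]{LT}. Apply this with $t=4\sqrt n$ to $\sum_{|\omega|>R}|c_\omega|$ and to $\sum_{|\omega|\le R}|c_\omega|$, bounding $(EY^2)^{1/2}$ by Minkowski's inequality.

\emph{Claim (3).} Let $J=\lfloor a\sqrt{\log n}/(2\pi\sqrt d)\rfloor$. Consider the span of the $D=J^d$ functions $\prod_i\sin(2\pi k_ix_i)$ with $1\le k_i\le J$, extended by zero outside $[0,1]^d$. An element $g$ of norm one satisfies $\int g=0$ and $\|\nabla g\|^2\le4\pi^2dJ^2$. Jensen's inequality for the probability density $(2\pi)^{-d}|\hat g|^2$ gives
$$\mathrm{Var}\int gW=\int|\hat g|^2d\mu_a\ge a^{-d}e^{-\pi^2dJ^2/a^2}\ge a^{-d}n^{-1/4}.$$
Apply Lemma \ref{lem:ball} to the projection of $W$ on this span. The probability in (3) is at most $(ea^dn^{-1/4}/D)^{D/2}\le n^{-D/8}$ for large $n$, and $D\gtrsim R^d$.

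\subsection{The random series}
For (1) take $a_R=R$, and require each of the $O(R^d)$ coefficients to be within $R^{-\beta-d-1}$ of the corresponding coefficient of $f_0^R$. Each requirement has probability $\gtrsim R^{-\beta-d-1}$.

For (2) take $K_1=2\pi\sqrt d$, so that $f\in V_R$. Then $\sum|c_\omega|\le n^2/3$ unless some $|\theta_k|$ exceeds a multiple of $n^{4/3}$. This has probability at most $e^{-n}$ for large $n$.

For (3), the $D=(2a+1)^d-1\gtrsim R^d$ non-constant coefficients have a joint density bounded by $C^D$. A ball of radius $n^{-1/4}$ in $\RR^D$ has volume at most $(2\pi en^{-1/2}/D)^{D/2}$. So the probability is at most $n^{-D/4}$ for large $n$.

\subsection{The Dirichlet process mixture}
The Fourier coefficients of $f=\phi_a*G$ are $e^{-|\omega|^2/(2a^2)}\hat G(\omega)$, with $|\hat G|\le1$. By \eqref{eq:gausstail}, Claim (2) holds for every $G$.

\emph{Claim (1).} We follow the usual scheme of deconvolution and discretization \cite{KRV,STG}. Let $a_R=K_2R/\sqrt{\log R}$ and
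$$g(x)=\sum_{|\omega|\le R}c(\omega)e^{|\omega|^2/(2a^2)}e^{i\omega\cdot x}.$$
Splitting the sum at $|\omega|=\sqrt a$ and using \eqref{eq:truncation},
$$\|g-f_0\|_\infty\lesssim a^{-1}+R^{1/(2K_2^2)}a^{(d/2-\beta)/2},$$
which tends to zero if $K_2$ is large. Hence $g$ is a probability density.

Let $J=\lceil K_3R\rceil$ with $K_3\ge1$. Let $G^*$ put mass $w_u=J^{-d}g(u)$ at each of the $J^d$ points $u$ of the grid of mesh $1/J$. Then $\hat G^*(\omega)=\sum_{l\in\ZZ^d}\hat g(\omega+2\pi Jl)$, which equals $\hat g(\omega)$ for $|\omega|\le J$. So $G^*$ is a probability measure, and the Fourier coefficients of $\phi_a*G^*$ and $f_0^R$ agree for $|\omega|\le J$. By \eqref{eq:gausstail}, $\|\phi_a*G^*-f_0^R\|_\infty\le R^{-\beta}/2$ for large $K_3$.

Let $t=R^{-\beta-d-2}$, and let $I_u$ be the cube of side $t$ centred at $u$. Write $G$ as the normalization of a gamma process $\Gamma$ with shape measure $\nu$. Consider the event that $\Gamma(I_u)\in[w_u,w_u+tJ^{-d}]$ for all $u$ and $\Gamma$ has mass at most $t$ outside the cubes. On this event $\sum_u|G(I_u)-w_u|\le3t$, and $G$ has mass at most $t$ outside the cubes. As $\|\phi_a\|_\infty\lesssim a^d$ and $\|\nabla\phi_a\|_\infty\lesssim a^{d+1}$, it follows that
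$$\|\phi_a*G-\phi_a*G^*\|_\infty\lesssim a^{d+1}t=o(R^{-\beta}).$$
The variables involved are independent. A gamma density with shape $s\le1$ is at least $se^{-2}/2$ on $(0,2]$, and $\nu(I_u)\asymp t^d$. So the event has probability at least $(ct^{d+1}J^{-d})^{J^d}\cdot ct^{|\nu|}\ge e^{-CR^d\log R}$, where $|\nu|$ is the total mass of $\nu$.

\emph{Claim (3).} Let $a>a_n=R/(K_1\sqrt{\log n})$, and note that $a_n\ge n^{c/(2d)}$ for large $n$. Put $J=\lfloor\kappa a_n\sqrt{\log n}\rfloor$. Suppose that $\|f-f_0\|\le n^{-1/4}$. Separating the frequencies below and above $a_n$,
$$\sum_{|k|_\infty<J}|\hat G(2\pi k)|^2\le e\|f\|^2+Cn^{4\pi^2d\kappa^2}\big(n^{-1/2}+a_n^{-2\beta}\big)\le C_0,$$
provided that $\kappa$ is small enough in terms of $c$.

Write $G=\sum_jw_j\delta_{z_j}$ in stick-breaking order. We use the Fej\'er kernel as in the theory of power sums \cite{Montgomery}. The function $\Phi(x)=\sum_{|k|_\infty<J}\prod_i(1-|k_i|/J)\,e^{2\pi ik\cdot x}$ is nonnegative and $\Phi(0)=J^d$. Therefore
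$$J^d\sum_jw_j^2\le\sum_{j,l}w_jw_l\Phi(z_j-z_l)\le\sum_{|k|_\infty<J}|\hat G(2\pi k)|^2\le C_0.$$
Let $D=\lfloor J^d/(5C_0)\rfloor$. By the Cauchy--Schwarz inequality, $\sum_{j\le D}w_j<1/2$. Now $-\log(1-\sum_{j\le D}w_j)$ is a sum of $D$ independent exponential variables of rate $|\nu|$. It is less than $\log2$ with probability at most $(|\nu|\log2)^D/D!$. Since $D\gtrsim R^d\ge n^c$, this is at most $e^{-c_1R^d\log n}$.\qed

\section{Technical lemmas}

\begin{lemma}\label{lem:elementary}
For $x,y\ge0$ and $z>0$,
$$\frac{(x^2-z^2)(y^2-z^2)}{z^2}\ge\frac12(x-z)^2-\frac52(x-y)^2.$$
\end{lemma}
\begin{proof}
If $(x-z)(y-z)\ge0$, the left side is at least
$$(x-z)(y-z)=\tfrac12\{(x-z)^2+(y-z)^2-(x-y)^2\}.$$
Otherwise put $s=(x\vee y)-z>0$ and $t=z-(x\wedge y)\in(0,z]$. The absolute value of the left side is
$$st(2z+s)(2z-t)/z^2\le4st+2s^2\le2(s+t)^2=2(x-y)^2,$$
and moreover $(x-z)^2\le(x-y)^2$.
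\end{proof}

\begin{lemma}\label{lem:lower}
Let $c>0$. For large $n$, all $R\ge n^c$ and all $f\in F_n(R)$ we have $\|f-f_0\|\ge b(2R)-2/n$.
\end{lemma}
\begin{proof}
Let $v$ be the approximant of $f$. The part of the Fourier series of $\chi v$ with frequencies above $2R$ vanishes in the periodic case. For (GP) its norm is at most $C_mn^2R^{-m}$ for every $m$, by the rapid decay of $\hat\chi$, and so it is at most $1/n$. Hence $b(2R)\le\|\chi(f_0-v)\|+1/n\le\|f-f_0\|+2/n$.
\end{proof}

\begin{lemma}\label{lem:sup}
Let $s\in(d/2,\beta)$ and $R=n^{1/(2s+d)}$. There is a $\kappa>0$ such that, for large $n$, every $f\in F_n(R)$ with $h(p_f,p_0)\le R^{-s}$ satisfies $\|f-f_0\|_\infty\le n^{-\kappa}$.
\end{lemma}
\begin{proof}
Let $v$ be the approximant of $f$, and put $g=v-f_0^R-c_f$ and $Y=\|g\|_\infty$. By (M2) and \eqref{eq:truncation}, $\int\min(g^2,1)\lesssim R^{-2s}$. The derivatives of $g$ of any fixed order $m\ge2$ are $O(n^2R^m)$. If $Y\ge1/n$, the Landau--Kolmogorov inequality along coordinate lines gives
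$$\|\nabla g\|_\infty\lesssim Y+Y^{1-1/m}(n^2R^m)^{1/m}\lesssim YRn^{3/m}.$$
So $|g|\ge Y/2$ on a set of measure $\gtrsim(Rn^{3/m})^{-d}$, and therefore $\min(Y^2,1)\lesssim R^{d-2s}n^{3d/m}$. For large $m$ this is a negative power of $n$. By \eqref{eq:truncation}, $\|f-f_0-c_f\|_\infty$ is then also bounded by a negative power of $n$. In the log-density model $|c_f|\le\|f-f_0-c_f\|_\infty$, because $\int(f-f_0)=0$.
\end{proof}

\begin{lemma}\label{lem:ball}
A Gaussian vector in $\RR^D$ with covariance at least $\sigma^2I$ falls in a given ball of radius $r$ with probability at most $(er^2/(D\sigma^2))^{D/2}$.
\end{lemma}
\begin{proof}
The density is at most $(2\pi\sigma^2)^{-D/2}$ and the volume is at most $(2\pi er^2/D)^{D/2}$.
\end{proof}

\begin{lemma}\label{lem:anti}
Let $\varrho_n=(n/\log n)^{1/(2\beta+d)}$. Almost surely, for every integer $Q\ge1$ and $w\in(0,1)$ there is a $t>0$ with
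$$\limsup_n\sup_{v\in V_{Q\varrho_n}}\Leb\{x:|Z(x)-v(x)|\le t\varrho_n^{-\beta}\}\le w.$$
\end{lemma}
\begin{proof}
It suffices to treat a fixed $Q$ and a fixed rational $w$. Write $V=V_{Q\varrho_n}$, and take an integer $J\asymp\varrho_n$ with $m=\lceil wJ^d\rceil\ge2\dim V$. For $u\in[0,1/J)^d$ consider the grid of points $u+j/J$, $j\in\{0,\dots,J-1\}^d$. For a real vector $z$,
$$\mathrm{Var}\sum_jz_jZ(u+j/J)=\sum_{k\in\ZZ^d}(1+|k|)^{-2\beta-d}\Big|\sum_jz_je^{2\pi ik\cdot j/J}\Big|^2\gtrsim J^{-2\beta}|z|^2,$$
by the discrete Parseval identity over $k\in\{0,\dots,J-1\}^d$.

Call $u$ bad if some $v\in V$ satisfies $|Z-v|\le t\varrho_n^{-\beta}$ at $m$ grid points. Fix a set $E$ of $m$ grid points, and project $Z|_E$ on the orthogonal complement of $V|_E$ in $\RR^E$. This complement has dimension at least $m/2$. If $E$ witnesses that $u$ is bad, the projection has norm at most $t\varrho_n^{-\beta}\sqrt m$. By Lemma \ref{lem:ball} this has probability at most $(Ct^2)^{m/4}$ for small $t$, where $C$ depends on $Q$ and $w$. There are at most $2^{J^d}$ sets $E$, so $P(u\text{ is bad})\le e^{-J^d}$ if $t$ is small enough.

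This bound is summable in $n$. By Fubini's theorem, the fraction of bad $u$ tends to zero almost surely. The measure in the statement is the average over $u$ of the fraction of grid points with $|Z-v|\le t\varrho_n^{-\beta}$. For every $v\in V$ it is therefore at most $w$ plus the fraction of bad $u$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} {\sc Aizenman, M., and Wehr, J.} Rounding effects of quenched randomness on first-order phase transitions. {\em Comm. Math. Phys. 130} (1990), 489--528.

\bibitem{Aminian} {\sc Aminian, G., Bu, Y., Toni, L., Rodrigues, M., and Wornell, G.} Information-theoretic characterizations of generalization error for the Gibbs algorithm. arXiv:2210.09864 (2022).

\bibitem{BLM} {\sc Boucheron, S., Lugosi, G., and Massart, P.} {\em Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{Castillo} {\sc Castillo, I.} Lower bounds for posterior rates with Gaussian process priors. {\em Electron. J. Stat. 2} (2008), 1281--1299.

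\bibitem{Cox} {\sc Cox, D.~D.} An analysis of Bayesian inference for nonparametric regression. {\em Ann. Statist. 21} (1993), 903--923.

\bibitem{Freedman} {\sc Freedman, D.} On the Bernstein--von Mises theorem with infinite-dimensional parameters. {\em Ann. Statist. 27} (1999), 1119--1140.

\bibitem{GZ} {\sc Gao, C., and Zhou, H.~H.} Rate exact Bayesian adaptation with modified block priors. {\em Ann. Statist. 44} (2016), 318--345.

\bibitem{GGV} {\sc Ghosal, S., Ghosh, J.~K., and van der Vaart, A.~W.} Convergence rates of posterior distributions. {\em Ann. Statist. 28} (2000), 500--531.

\bibitem{GvdV} {\sc Ghosal, S., and van der Vaart, A.~W.} {\em Fundamentals of Nonparametric Bayesian Inference}. Cambridge University Press, 2017.

\bibitem{HS} {\sc Hadji, A., and Szab\'o, B.} Can we trust Bayesian uncertainty quantification from Gaussian process priors with squared exponential covariance kernel? {\em SIAM/ASA J. Uncertain. Quantif. 9} (2021), 185--230. arXiv:1904.01383.

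\bibitem{HN} {\sc Hatsell, C., and Nolte, L.} Some geometric properties of the likelihood ratio. {\em IEEE Trans. Inform. Theory 17} (1971), 616--618.

\bibitem{KRV} {\sc Kruijer, W., Rousseau, J., and van der Vaart, A.~W.} Adaptive Bayesian density estimation with location-scale mixtures. {\em Electron. J. Stat. 4} (2010), 1225--1257.

\bibitem{LT} {\sc Ledoux, M., and Talagrand, M.} {\em Probability in Banach Spaces}. Springer, 1991.

\bibitem{Lo} {\sc Lo, A.~Y.} On a class of Bayesian nonparametric estimates: I. Density estimates. {\em Ann. Statist. 12} (1984), 351--357.

\bibitem{Montgomery} {\sc Montgomery, H.~L.} {\em Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}. American Mathematical Society, 1994.

\bibitem{Nychka} {\sc Nychka, D.} Bayesian confidence intervals for smoothing splines. {\em J. Amer. Statist. Assoc. 83} (1988), 1134--1143.

\bibitem{Ray} {\sc Ray, K.} Adaptive Bernstein--von Mises theorems in Gaussian white noise. {\em Ann. Statist. 45} (2017), 2511--2536.

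\bibitem{RS} {\sc Rousseau, J., and Szab\'o, B.} Asymptotic frequentist coverage properties of Bayesian credible sets for sieve priors. {\em Ann. Statist. 48} (2020), 2155--2179. arXiv:1609.05067.

\bibitem{Royen} {\sc Royen, T.} A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. {\em Far East J. Theor. Stat. 48} (2014), 139--145.

\bibitem{STG} {\sc Shen, W., Tokdar, S.~T., and Ghosal, S.} Adaptive Bayesian multivariate density estimation with Dirichlet mixtures. {\em Biometrika 100} (2013), 623--640.

\bibitem{Sniekers} {\sc Sniekers, S., and van der Vaart, A.~W.} Adaptive Bayesian credible sets in regression with a Gaussian process prior. {\em Electron. J. Stat. 9} (2015), 2475--2527.

\bibitem{Stein} {\sc Stein, C.} Estimation of the mean of a multivariate normal distribution. {\em Ann. Statist. 9} (1981), 1135--1151.

\bibitem{SVZ} {\sc Szab\'o, B., van der Vaart, A.~W., and van Zanten, J.~H.} Frequentist coverage of adaptive nonparametric Bayesian credible sets. {\em Ann. Statist. 43} (2015), 1391--1428.

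\bibitem{vdVvZ} {\sc van der Vaart, A.~W., and van Zanten, J.~H.} Adaptive Bayesian estimation using a Gaussian random field with inverse gamma bandwidth. {\em Ann. Statist. 37} (2009), 2655--2675.

\bibitem{Watanabe} {\sc Watanabe, S.} Asymptotic equivalence of Bayes cross validation and widely applicable information criterion in singular learning theory. {\em J. Mach. Learn. Res. 11} (2010), 3571--3594.

\end{thebibliography}

\end{document}
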